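\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bL}{\mathbb L}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\mathscr D}
\newcommand{\M}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
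\newcommand{\hS}{\widehat\Sigma}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lag}{Lag}
\DeclareMathOperator{\Seed}{Seed}

\begin{document}

\title{Mutated Lagrangian fillings are determined by their cluster seeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two exact Lagrangian fillings obtained from a given one by Lagrangian disk surgeries are Hamiltonian isotopic whenever they have the same cluster seed. This holds for arbitrary Legendrian links, provided the compressing curves are initially taut and remain embedded. For every positive braid, it shows that the fillings constructed by Casals and Gao are in bijection with cluster seeds, which proves their injectivity conjecture on this class of fillings. It also implies that a finite index subgroup of the cluster modular group acts by Legendrian loops. The key step is to show that a seed determines the Legendrian boundaries of the cocores of the skeleton, by using tilting theory in a graded model for the Fukaya category of the filling.
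\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic problem in symplectic topology is to decide when two Lagrangian submanifolds are Hamiltonian isotopic. Floer theory and microlocal sheaves supply many invariants that tell Lagrangians apart, but they seldom produce an isotopy when the invariants agree.

This gap is especially visible for exact Lagrangian surfaces in $\R^4$ that bound a fixed Legendrian link. Such a surface can be modified by collapsing a Lagrangian disk attached to it and resolving the resulting double point in the other way. This disk surgery can be iterated, and its effect on the invariants is a mutation in a cluster algebra. Different sequences of mutations often lead to the same seed, and for a general quiver no generating set for these coincidences is known. This article shows that each of them comes from a Hamiltonian isotopy.

\subsection{Summary}
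We study the fillings obtained from one filling $L$ by iterated surgeries along a system of compressing disks. The main result is that the cluster seed is a complete invariant of these fillings. For closures of positive braids, their Hamiltonian isotopy classes are therefore exactly the vertices of the exchange graph. There is no restriction on the cluster type, and in particular wild types are included.

The proof does not decompose a cycle of the exchange graph into simpler cycles. Instead, it attaches a Legendrian link to each filling, shows that this link determines the filling, and shows that the seed determines the link.

\subsection{Scientific context}
Let $\La_\beta$ be the Legendrian rainbow closure of a positive braid $\beta$. Its moduli of microlocal rank one sheaves, or its augmentation variety, carries a cluster structure, and Lagrangian fillings give toric charts in it \cite{STWZ,GSW,CW}. These charts have been used to distinguish infinitely many fillings \cite{CG22}. Casals conjectured that they classify fillings \cite[Section 5]{Cas}. More recently, Casals and Li \cite{CL24} considered an arbitrary link $\La$ and a filling with an $\bL$-compressing system, and constructed regular functions on a stack $\M(\La,\mathfrak t)$ that serves as a model for the moduli space of fillings. How faithful this model is depends on whether a chart remembers its filling.

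The existence half of the classification is known. Building on Yau's disk surgery \cite{Yau} and its extension to skeleta by Shende, Treumann and Williams \cite{STW}, Casals and Gao \cite{CG24} showed that a particular filling of $\La_\beta$ admits arbitrary sequences of disk surgeries. Their map $\mathfrak C$ from fillings with $\bL$-compressing systems to seeds is therefore surjective. They conjectured that it is injective.

Much less is known about uniqueness. Fillings have been classified for the unknot \cite{EP} and for the Hopf link \cite{Tho}, and particular fillings have been identified with each other by diagrammatic moves, see e.g.~\cite{CZ,CL22}. To our knowledge, it was not known whether two fillings of \cite{CG24} with the same seed are Hamiltonian isotopic. Checking squares and pentagons does not settle this, as these are not known to generate the cycles of the exchange graphs in question, cf.~\cite[Section 1.2]{STW}.

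\subsection{Main results}
Let $L\subset(\R^4,\lambda_{\rm st})$ be a connected oriented embedded exact Lagrangian filling of a Legendrian link $\La\subset(S^3,\xi_{\rm st})$. We assume $b_1(L)\geq2$ throughout. An \emph{$\bL$-compressing system} $\D$ consists of Lagrangian disks $D_1,\dots,D_n$ attached to $L$ along the conormals of embedded oriented curves $\g_1,\dots,\g_n$, with interiors disjoint from $L$ and from each other \cite{CG24}. The classes $[\g_i]$ are usually required to be a basis of $H_1(L)$. We only need them to be linearly independent.

The system is \emph{taut} if the curves satisfy Definition \ref{def:taut}, which holds if they are pairwise in minimal position. A surgery along $D_k$ is \emph{admissible} if, in minimal position, each $\g_j$ crosses $\g_k$ in one direction only. This is the condition under which the curves stay embedded. Between surgeries the curves may be moved through taut systems, for instance by triple point moves and by removing bigons. An admissible sequence of surgeries determines a seed, considered up to relabeling, of the cluster algebra whose initial exchange matrix is the intersection matrix of the $\g_i$.

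\begin{thm}[``Seeds determine fillings'']\label{thm:main}
Let $\La$ be a Legendrian link and $L$ a filling of $\La$ with a taut $\bL$-compressing system $\D$. Let $L'$ and $L''$ be obtained from $(L,\D)$ by two admissible sequences of Lagrangian disk surgeries.

If the two sequences lead to the same cluster seed, then $L'$ and $L''$ are related by a compactly supported Hamiltonian isotopy of $\R^4$.
\end{thm}

Theorem \ref{thm:main} is proven in Section \ref{ssec:mainproof}. Let $\beta$ be a positive braid word in which every generator appears. Denote by $\Lag^\mu(\La_\beta)$ the set of Hamiltonian isotopy classes of fillings obtained by disk surgeries from the initial filling of \cite{CG24}, and by $\Seed(\beta)$ the set of seeds of the augmentation variety of $\La_\beta$.

\begin{cor}[``Injectivity for positive braids'']\label{cor:braids}
For every such $\beta$, the Casals--Gao map restricts to a bijection $\Lag^\mu(\La_\beta)\to\Seed(\beta)$, under which disk surgeries correspond to mutations.
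\end{cor}

For the next two results we assume, as in \cite{CL24}, that $L\cup D_1\cup\dots\cup D_n$ is a relative Lagrangian skeleton of $(\R^4,\La)$. For positive braids this holds by \cite[Sections 1.3 and 3.1]{CL24}, see also \cite[Section 5]{BRW}. Choose basepoints $\mathfrak t\subset\La$, at least one on each component, and let $T_N(L')\subset\M(\La,\mathfrak t)$ be the open chart of rank $N$ local systems on a filling $L'$.

\begin{cor}[``Rank one charts determine fillings'']\label{cor:charts}
Suppose that $\D$ is taut and gives a skeleton. For $L',L''$ obtained by admissible sequences of surgeries, the following are equivalent:
\begin{enumerate}
\item $L'$ and $L''$ are Hamiltonian isotopic;
\item $T_N(L')=T_N(L'')$ for all $N$;
\item $T_1(L')=T_1(L'')$;
\item the two sequences lead to the same seed.
\end{enumerate}
\end{cor}

In particular, the nonabelian charts of \cite{STW} have all the periodicities of the commutative ones. Certain cluster automorphisms are known to be induced by Legendrian loops \cite{CG22,Hug}. Up to finite index, all of them are:

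\begin{cor}[``Cluster automorphisms are virtually Legendrian loops'']\label{cor:loops}
Suppose that $\D$ is taut, gives a skeleton, and that all sequences of surgeries are admissible, as for $\La_\beta$. Let $L_s$ be the filling with seed $s$. The cluster modular group has a finite index subgroup $\cG_0$ such that each $g\in\cG_0$ is induced by a Legendrian loop of $\La$: concatenation with the trace of the loop sends $L_s$ to $L_{gs}$ for every $s$.
\end{cor}

\begin{remark}
We do not prove that every filling of $\La_\beta$, or every element in the domain of $\mathfrak C$, is obtained by disk surgeries from the initial one. Corollary \ref{cor:braids} reduces the classification of fillings of $\La_\beta$ to that statement.
\end{remark}

\subsection{Outline of the argument}
A neighborhood of $L\cup D_1\cup\dots\cup D_n$ is a Weinstein manifold $W$, and each sequence of surgeries gives a new handle decomposition of $W$. The proof has three ingredients.

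\begin{enumerate}
\item The belt circles of the handles form a Legendrian link in $\partial_\infty W$. This link determines the filling, by Proposition \ref{prop:belt}. The inputs are the computation of the contact mapping class group of a cosphere bundle \cite{Gir,GM} and Gromov's theorem on symplectomorphisms of $\R^4$ \cite{Gro}.

\item Every primitive homotopy class of curves in $L$ gives a canonical Legendrian knot in $\partial_\infty W$, and the belt circles are among these knots. A surgery permutes the knots by an explicit one-sided Dehn twist, by Proposition \ref{prop:transport}. We control Legendrian isotopy classes with the curve shortening flow, in the spirit of \cite{Ang05}.

\item Along a cycle of the exchange graph, the composite of the one-sided twists returns the relevant classes to themselves, by Theorem \ref{thm:period}. To prove this, we lift the $\Z/2$-graded Fukaya category of the surface $L$ to a $\Z$-graded category in which the twists become tilts of a $t$-structure. The lift is suggested by the relation between curves and 3-Calabi--Yau categories in \cite{Sei,Smi,CG24}, and the tilting arguments follow ideas from \cite{Ami,Nag}.
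\end{enumerate}

Section \ref{sec:curves} develops the necessary facts on curves. Section \ref{sec:pres} establishes (1) and (2), Section \ref{sec:period} establishes (3), and Section \ref{sec:proofs} concludes.

\medskip
\noindent{\bf Notation}: $\Sigma$ is a compact connected oriented surface with nonempty boundary and $\chi(\Sigma)<0$. Its diffeomorphisms are the identity near $\partial\Sigma$. The reverse of an oriented curve $\g$ is $\bar\g$, and $[b]_+=\max(b,0)$. A \emph{Liouville isomorphism} is a diffeomorphism $\iota$ such that $\iota^*\lambda-\lambda$ is the differential of a compactly supported function. It induces a contactomorphism $\partial\iota$ of ideal boundaries, which determines $\iota$ outside a compact set.

\section{Taut systems of curves}\label{sec:curves}

This section introduces the systems of curves that we use. Subsection \ref{ssec:straight} shows that they can be straightened canonically, and Subsection \ref{ssec:twist} shows that they are preserved by one-sided twists.

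\subsection{Straightening}\label{ssec:straight}
Fix a hyperbolic metric on $\Sigma$ with strictly convex boundary. A \emph{system} is a finite list of oriented immersed closed curves in the interior of $\Sigma$, none of them null-homotopic. Their lifts to the universal cover are called \emph{strands}. We co-orient curves to the left and denote by $\ell(\cK)\subset V:=S^*\Sigma$ the conormal lift of a system $\cK$. A tangency is \emph{direct} if the two orientations agree.

\begin{definition}\label{def:taut}
A system is \emph{taut} if each strand is embedded, and any two distinct strands have no direct tangency and no two common points that occur in the same order along both. A curve $\delta$ crosses a curve $\g$ \emph{minimally} if they are transverse and each strand of $\delta$ meets each strand of $\g$ at most once.
\end{definition}

The conormal lift of a taut system is an embedded Legendrian link. In a taut system, two strands with the same oriented axis are disjoint, since their common points would recur periodically in the same order. It follows that each curve is primitive in $\pi_1(\Sigma)$.

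Let $\cC$ be the set of primitive free homotopy classes of oriented curves. The geodesics in distinct classes of $\cC$ form a taut system, and so do essential embedded curves that are pairwise in minimal position. Triple point moves and removals of bigons create no intersection points, and so they move a taut system through taut systems.

\begin{lemma}\label{lem:straight}
\begin{enumerate}
\item The curve shortening flow of a taut system exists for all time and preserves tautness and minimal crossing. Each curve converges smoothly to its geodesic.
\item The space of taut systems in given pairwise distinct classes is connected and simply connected.
\item Let $\G\cup\cK$ be taut, where each of $\G$ and $\cK$ represents pairwise distinct classes. Then it can be deformed through taut systems until every curve is a geodesic, except that a curve of $\cK$ homotopic to a curve of $\G$ is a small parallel push-off of it.
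\end{enumerate}
\end{lemma}

\begin{proof}
We first check that tautness is $C^1$-open. Up to deck transformations, only finitely many pairs of strands come close to each other. Strands with the same oriented axis are just required to be disjoint. If the axes are different, the common points lie in a compact set. If the axes are opposite, the pairs of common points in the same order lie in a compact set modulo translation. Thus, along a convergent sequence of systems, such pairs subconverge to a pair in the same order or to a direct tangency. This proves openness. Minimal crossing is open for the same reason.

Each curve lifts to an embedded closed curve in the hyperbolic cylinder associated to its class. By Grayson's theorem \cite{Gra}, its flow exists for all time, stays embedded there, and converges to the unique closed geodesic. It stays in $\Sigma$ by convexity.

We now use the Sturmian theorem \cite{Ang88}. If two evolving strands do not coincide for all time and have a common point at time $t_0>0$, then at all slightly earlier times they have a common point nearby, and at least two if the point is a tangency. Hence a failure of tautness or of minimal crossing at time $t_0$ implies a failure at earlier times. There is no first time of failure, which proves (1).

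Closed geodesics in negative curvature are stable under the flow. The flow therefore carries any compact family of taut systems into the set of $C^1$-small normal graphs over the geodesics. Such graphs form a taut system exactly when those over the same oriented geodesic are disjoint. Once their order is fixed, this is a convex condition. Statements (2) and (3) follow by linear interpolation.
\end{proof}

\subsection{One-sided twists}\label{ssec:twist}
Let $\g$ be an essential embedded curve and $A=S^1_\theta\times[-1,1]_z$ an oriented annular neighborhood of it, with $\g=\{z=0\}$ oriented by $\theta$. Consider the Dehn twist
$$\tau(\theta,z)=(\theta-2\pi\rho(z),z),$$
where $\rho$ increases from $0$ near $z=-1$ to $1$ near $z=1$. A crossing of a curve with $\g$ is \emph{positive} if $z$ decreases along the curve, and \emph{negative} otherwise.

A taut system containing $\g$ is \emph{adapted} to $A$ if every other curve crosses $\g$ minimally and meets $A$ in graphs $\theta=\theta(z)$, $z\in[-1,1]$, with $|\theta'|<1$. The \emph{one-sided twist} $h^+_\g$ applies $\tau$ to the positive arcs and leaves everything else unchanged, as in \cite{STW}. Similarly, $h^-_\g$ applies $\tau^{-1}$ to the negative arcs. Both operations insert a copy of $\g$, with its own orientation, at each crossing that they affect.

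\begin{lemma}\label{lem:twist}
If $\cK$ is adapted to $A$, then $h^\pm_\g(\cK)$ is taut, for either orientation of its curve $\g$, and its other curves cross $\g$ minimally. The one-sided twists induce bijections of $\cC$ that fix $\g$ and $\bar\g$. For any diffeomorphism $f$, they satisfy
\begin{equation}\label{eq:twists}
h^-_\g=\tau^{-1}h^+_\g,\qquad (h^+_\g)^{-1}=h^-_{\bar\g},\qquad f\,h^\pm_\g=h^\pm_{f\g}\,f.
\end{equation}
\end{lemma}

\begin{proof}
The lifts of $A$ are strips that cut the universal cover into regions, and the adjacency graph of strips and regions is a tree. Each old strand follows a path without backtracking in this tree. A new strand is assembled from lifts of the same segments outside $A$, joined by arcs across strips, so it does not backtrack either. Hence it is embedded and crosses each strip at most once.

Suppose that two distinct new strands have common points $x,y$ in the same order. Their subarcs from $x$ to $y$ visit the same strips and move in the same direction in each of them, including any strip that contains $x$ or $y$. The two subarcs were thus twisted in the same strips. Undoing the twists in these strips is a diffeomorphism of the universal cover. It takes the subarcs to subarcs of two distinct old strands with the same endpoints, contradicting tautness. Direct tangencies are excluded in the same way.

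The class of $h^\pm_\g(\delta)$ does not change when $\g$ and $\delta$ are deformed with $\g$ embedded and the crossings transverse. By Lemma \ref{lem:straight}(1), it depends only on the classes of $\g$ and $\delta$. The identities \eqref{eq:twists} hold on representatives.
\end{proof}

\begin{definition}
A \emph{configuration} is a taut system $\G=(\g_1,\dots,\g_n)$ of embedded curves with linearly independent homology classes. Its exchange matrix $(b_{kj})$ is the signed count of crossings of $\g_j$ with $\g_k$. An index $k$ is \emph{admissible} if, in minimal position, no $\g_j$ has crossings of both signs with $\g_k$. In this case, the configuration $\mu_k^\pm\G$ has curves
$$\g'_k=\bar\g_k,\qquad \g_j'=h^\pm_{\g_k}(\g_j)\quad(j\neq k).$$
\end{definition}

Each $\g'_j$ is embedded, because it is $\g_j$ or its image under a Dehn twist. We have $[\g_j']=[\g_j]+[\pm b_{kj}]_+[\g_k]$ for $j\ne k$, so the exchange matrix changes by the Fomin--Zelevinsky rule.

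\begin{lemma}\label{lem:addcurves}
Let $\G$ be a configuration adapted to an annulus $A$ around $\g_k$, and let $\ba$ be a list of distinct classes in $\cC$. There is a path of adapted systems from $\G$ to a system $\G^*$, and a system $\cK$ in the classes $\ba$, such that $\G^*\cup\cK$ is adapted.
\end{lemma}

\begin{proof}
Deform $\G$ to the geodesic system by Lemma \ref{lem:straight}. All curves keep crossing $\g_k$ minimally. Let $\cK$ consist of the geodesics in the classes $\ba$, pushed off slightly if the class is $\bar\g_k$ or one of the $\g_j$. After composing with an ambient isotopy, we obtain a path $\G_s$ that starts at $\G$ and keeps $\g_k$ fixed, and a taut system $\G_1\cup\cK$ whose other curves cross $\g_k$ minimally.

Let $g_u$ be the flow of a vector field supported near $A$ and equal to $z\partial_z$ on $A$. For $u\geq0$ it preserves adapted systems. For a large $u_0$, the systems $g_{u_0}\G_s$ and $g_{u_0}(\G_1\cup\cK)$ are all adapted. The required path is $g_u\G$, $u\in[0,u_0]$, followed by $g_{u_0}\G_s$.
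\end{proof}

\section{Presentations and their Legendrian links}\label{sec:pres}

Subsections \ref{ssec:handles} and \ref{ssec:surgery} describe disk surgeries as changes of a handle decomposition. Subsection \ref{ssec:transport} follows Legendrian links through these changes, and Subsection \ref{ssec:belt} recovers a filling from its belt link.

\subsection{Handles and presentations}\label{ssec:handles}
Let $\hS$ be $\Sigma$ with cylindrical ends attached, and set $W_\Sigma=T^*\hS$. We use the canonical Liouville form, modified over the ends so that $W_\Sigma$ is a Liouville manifold in which $\hS$ is conical. Its ideal boundary is $Y_\Sigma=V\cup N$, where $N$ is a neighborhood of the Legendrian link $\partial_\infty\hS$.

The model handle is $H=\C_x\times\C_y$ with Liouville form $2y\cdot dx+x\cdot dy$, where the dot is the real inner product. Write covectors on $S^1_\theta\times\R_z$ as $p\,d\theta+q\,dz$. The formulas
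\begin{equation}\label{eq:handle}
x=q^{-1}e^{i\theta},\qquad y=q^2(z+ip/q)\,e^{i\theta}
\end{equation}
identify $\{x\neq0\}\subset H$ with $\{q>0\}\subset T^*(S^1\times\R)$, preserving Liouville forms. The latter is the symplectization of $J^1S^1$.

To attach a handle along a Legendrian knot with a parametrized standard neighborhood, we glue in $\{|x|^2|y|<\varepsilon\}$ by \eqref{eq:handle}. This adds exactly the cocore $\{x=0\}$, whose ideal boundary is the \emph{belt circle}. For a configuration $\G$, let $W(\G)$ be the result of attaching handles to $W_\Sigma$ along $\ell(\G)$, and let $Y(\G)$ be its ideal boundary. The following facts are immediate from the model.

\begin{enumerate}
\item[(H1)] The complement of the belt circles in $Y(\G)$ is $Y_\Sigma\setminus\ell(\G)$.
\item[(H2)] A Liouville isomorphism whose boundary map matches the parametrized neighborhoods of two attaching links extends over the cocores.
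\item[(H3)] The conormal lift of a small push-off of $\g_i$, to either side, is Legendrian isotopic to the $i$th belt circle within the handle. The isotopy is $\theta\mapsto(se^{i\theta},\pm e^{i\theta})$, with $s$ decreasing to $0$.
\end{enumerate}
We also use that the parametrized standard neighborhood of an oriented Legendrian knot is unique up to contact isotopy.

\begin{definition}
Fix a configuration $\G_0$ and set $W=W(\G_0)$. A \emph{presentation} $P=(\G,\iota)$ consists of a configuration $\G$ and a Liouville isomorphism $\iota:W(\G)\to W$ such that $\partial\iota$ is the identity near $N$. Its Lagrangian is $L(P)=\iota(\hS)$. Its \emph{belt link} is the image of the belt circles in $\partial_\infty W\setminus N$. The initial presentation is $P_0=(\G_0,\mathrm{id})$.
\end{definition}

Two moves change a presentation without changing its Lagrangian.
\begin{enumerate}
\item[(M1)] A path of taut systems from $\G$ to $\G'$ lifts to a Legendrian isotopy. Extend it to a contact isotopy supported in the interior of $V$, lift this to the symplectization, and cut it off near the zero section. By (H2), this identifies $W(\G)$ with $W(\G')$.
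\item[(M2)] The cotangent lift of a diffeomorphism $f$ identifies $W(\G)$ with $W(f\G)$.
\end{enumerate}

\subsection{Disk surgery}\label{ssec:surgery}
The third move is the skeletal surgery of \cite{STW}. We include a construction, based on Lutz's argument for invariant contact structures \cite{Lut}, because we need to know its effect on all conormal lifts.

\begin{prop}\label{prop:surgery}
Let $\g$, $A$ and $\tau$ be as in Subsection \ref{ssec:twist}. There is a Liouville isomorphism $\Psi:W(\g)\to W(\bar\g)$, equal to the identity away from the part over the interior of $A$, with the following properties.
\begin{enumerate}
\item Over $A$, the map $\psi=\partial\Psi$ is the cotangent lift of $\tau$ on $\{p\geq|q|\}$ and the identity on $\{p\leq-|q|\}$.
\item $\Psi^{-1}(\hS)$ is the Lagrangian disk surgery of $\hS$ along the core of the handle.
\end{enumerate}
\end{prop}

\begin{proof}
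Let $M$ and $M'$ be the parts of $W(\g)$ and $W(\bar\g)$ over $A$, including the cocores. The rotation in $\theta$ acts on both, with moment map $p$ and a single fixed point, the origin of $H$. Their ideal boundaries are principal circle bundles over annuli.

We first construct $\psi$. It is prescribed by (1) and by being the identity near $z=\pm1$. In both base annuli the remaining region consists of two disks, each meeting $\{p=0\}$ in one arc. Extend the map of bases over these disks, preserving the sign of $p$.

Normalize $p^2+q^2=1$. By \eqref{eq:handle}, over the disk around $\ell(\g)$ the source bundle is trivialized, up to homotopy, by the angle $\theta+\arg(z+ip)$, and the target by $\theta$. Over the disk around $\ell(\bar\g)$, the source is trivialized by $\theta$ and the target by $\theta-\arg(z+ip)$. On the boundary of either disk, the prescribed map changes the angle by
$$-2\pi\rho(z)\,\mathbf 1_{p>0}-\arg(z+ip)\pmod{2\pi}.$$
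Traverse the boundary so that $z$ increases on the side $p>0$. The first term contributes $-2\pi$ and the second $+2\pi$. The degree is zero, so the prescribed map extends to an equivariant diffeomorphism $\psi_0$.

Choose invariant contact forms $\alpha,\alpha'$ on the source and the target. The functions $\alpha(\partial_\theta)$ and $\psi_0^*\alpha'(\partial_\theta)$ have the same sign and vanish transversally on the same set. After rescaling, they are equal to one function $u$, and then $\alpha=\psi_0^*\alpha'$ on the prescribed region. For fixed $u$, the expression
$$\iota_{\partial_\theta}(\alpha\wedge d\alpha)=u\,d\alpha+\alpha\wedge du$$
is linear in $\alpha$. Thus the linear path from $\alpha$ to $\psi_0^*\alpha'$ consists of contact forms. Gray's theorem corrects $\psi_0$ to an equivariant contactomorphism $\psi$ satisfying (1).

We now extend $\psi$ to the interior. The quotients $M/S^1$ and $M'/S^1$ are fibered by $p$ over $\R$, with strips as fibers and one marked point in the fiber $p=0$. The symplectization of $\psi$, together with the identity near $z=\pm1$, prescribes a fiber-preserving map outside a compact set. Near the marked points we prescribe the map induced by an equivariant linear symplectomorphism of the two handles.

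By Smale's theorem that $\mathrm{Diff}(D^2,\partial D^2)$ is contractible, these data extend to a fiber-preserving diffeomorphism of the quotients. The obstruction to lifting it to the circle bundles lies in $H^2(S^2\times I,S^2\times\partial I)=0$. We obtain an equivariant diffeomorphism $\Psi_0:M\to M'$ that preserves $p$ and is symplectic near the fixed point and outside a compact subset of the interior.

For a fixed moment map, $\iota_{\partial_\theta}\omega^2=-2\,dp\wedge\omega$ is linear in $\omega$. Hence the linear path from $\omega$ to $\Psi_0^*\omega'$ is symplectic. The interior of $M$ is diffeomorphic to $\R^4$, so the equivariant Moser argument with compact supports gives a Liouville isomorphism $\Psi$.

Finally, the zero section and the preimage of the zero section of $M'$ are invariant annuli in $\{p=0\}$. They project to two arcs across the reduced strip, with the same ends. The map $\Psi$ preserves each end $q\to\pm\infty$ of the strip, whereas the marked point lies on the side $q>0$ for $M$ and on the side $q<0$ for $M'$. The two arcs therefore pass on opposite sides of the marked point. This is the standard model of the disk surgery.
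\end{proof}

If a system is adapted to $A$, then its positive arcs lift to $\{p>|q|\}$ and its negative arcs to $\{p<-|q|\}$. Thus $\psi$ sends $\ell(\delta)$ to $\ell(h^+_\g\delta)$ for each curve $\delta\neq\g$ of the system. This gives the last move.
\begin{enumerate}
\item[(M3)] If $k$ is admissible and $\G$ is adapted to an annulus around $\g_k$, then $\Psi$ extends by (H2) to an identification of $W(\G)$ with $W(\mu^+_k\G)$.
\end{enumerate}
An \emph{admissible sequence of surgeries} is a sequence of moves (M1)--(M3), with arbitrary auxiliary choices. Its seed is obtained by mutating at the indices of the moves (M3).

Let us relate this to $\R^4$. Given $(L,\D)$, identify $L$ with $\hS$ and let $\G_0$ consist of the boundary curves. A neighborhood of $L\cup D_1\cup\dots\cup D_n$ is symplectomorphic to a neighborhood $U\subset W$ of the union of $\hS$ and the cores. The two Liouville forms on $U$ differ by an exact form, since $H_1(L)\to H_1(U)$ is onto.

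The backward Liouville flow of $W$ preserves $\hS$ and eventually takes any compact set into $U$. It therefore takes $L(P)$ to an exact filling of $\La$ in $\R^4$. The primitive of the Liouville form of $W$ on $L(P)$ can be taken to vanish on the ends, so the Hamiltonian isotopy class of this filling does not depend on the flow time. This is the filling obtained from $(L,\D)$ by the given sequence of surgeries.

\subsection{The Legendrian link of a list of classes}\label{ssec:transport}
Let $P=(\G,\iota)$ be a presentation and $\ba$ a list of distinct classes in $\cC$. Use (M1) to move $\G$ to a position where it extends to a taut system $\G\cup\cK$, with $\cK$ in the classes $\ba$. By definition, $\cB(P,\ba)$ is the Legendrian isotopy class of the oriented link $\partial\iota(\ell(\cK))$ in $\partial_\infty W\setminus N$.

This class is independent of the choices. Indeed, by Lemma \ref{lem:straight}(3) we may assume that $\G\cup\cK$ consists of geodesics and push-offs. By Lemma \ref{lem:straight}(2), any two paths from $\G$ to the geodesic system are homotopic, so they act in the same way on isotopy classes of links in the complement of $\ell(\G)$. By (H3), the side of a push-off does not matter. Fact (H3) also shows that
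\begin{equation}\label{eq:belt}
\cB(P,\G)\text{ is the class of the belt link of }P.
\end{equation}

\begin{prop}\label{prop:transport}
Let $P'$ be obtained from $P$ by one move. Let $\Theta:\cC\to\cC$ be the identity for \emph{(M1)}, the map induced by $f$ for \emph{(M2)}, and $h^+_{\g_k}$ for \emph{(M3)}. Then $\cB(P',\Theta\ba)=\cB(P,\ba)$ for every $\ba$.
\end{prop}

\begin{proof}
The first two cases follow from the definition. For (M3), take the path $\G_s$ of adapted systems and the system $\cK$ from Lemma \ref{lem:addcurves}, and use them to compute $\cB(P,\ba)$. By Lemma \ref{lem:twist}, the systems $\mu_k^+\G_s$ are taut and the last one extends to a taut system by adding $h^+_{\g_k}\cK$. They can thus be used to compute $\cB(P',\Theta\ba)$.

The contactomorphism $\psi$ carries the Legendrian isotopy of the attaching circles with $j\ne k$ defined by the first path to the one defined by the second path. It also carries $\ell(\cK)$ to $\ell(h^+_{\g_k}\cK)$. The two classes therefore agree.
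\end{proof}

\subsection{The belt link determines the Lagrangian}\label{ssec:belt}
We use the following result, stated by Giroux \cite{Gir}, with a corrected proof in \cite[Section 2]{GM}.

\begin{thm}[Giroux, Giroux--Massot]\label{thm:GM}
Every co-orientation preserving contactomorphism of $V=S^*\Sigma$ that is the identity near $\partial V$ is isotopic, through such contactomorphisms, to the cotangent lift of a diffeomorphism of $\Sigma$.
\end{thm}

\begin{prop}\label{prop:belt}
Let $P'=(\G',\iota')$ and $P''=(\G'',\iota'')$ be presentations whose oriented belt links are Legendrian isotopic in $\partial_\infty W\setminus N$, up to reordering. Then a compactly supported symplectomorphism of $W$ takes $L(P')$ to $L(P'')$.
\end{prop}

\begin{proof}
A contact isotopy of $\partial_\infty W$ supported away from $N$ extends to a Hamiltonian isotopy supported so close to infinity that it fixes $L(P'')$. After changing $\iota''$ by such an isotopy, we may assume that
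$$\phi:=(\partial\iota'')^{-1}\circ\partial\iota':Y(\G')\longrightarrow Y(\G'')$$
matches the belt circles and is the identity near them in the coordinates of $H$.

By (H1), $\phi$ restricts to a contactomorphism from $Y_\Sigma\setminus\ell(\G')$ to $Y_\Sigma\setminus\ell(\G'')$. Near the attaching links it is the identity in the parametrized neighborhoods. It therefore extends to a contactomorphism $\chi$ of $Y_\Sigma$ that matches these neighborhoods and is the identity near $N$.

By Theorem \ref{thm:GM}, $\chi$ is the composite of a cotangent lift and the time-one map of a contact isotopy supported in the interior of $V$. Each factor extends to a Liouville automorphism of $W_\Sigma$ that preserves $\hS$. By (H2), their composite extends to a Liouville isomorphism $\Xi:W(\G')\to W(\G'')$ with $\Xi(\hS)=\hS$ and $\partial\Xi=\phi$.

The map $\iota''\circ\Xi\circ(\iota')^{-1}$ takes $L(P')$ to $L(P'')$. It induces the identity on $\partial_\infty W$, and so it is compactly supported.
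\end{proof}

\section{Periodicity of one-sided twists}\label{sec:period}

This section proves Theorem \ref{thm:period}, a statement about curves on a surface. Subsection \ref{ssec:fuk} expresses one-sided twists as cones in the Fukaya category of $\Sigma$. Subsections \ref{ssec:graded} and \ref{ssec:clean} lift them to a graded category, and Subsection \ref{ssec:periodproof} concludes.

Consider a sequence of indices $k_1,\dots,k_m$ and an exchange matrix $(b_{kj})$. The $c$-vectors start as the standard basis $e_1,\dots,e_n$. Each of them is nonnegative or nonpositive \cite{DWZ}. If $\epsilon$ is the sign of $c_k$, the mutation at $k$ changes them by
\begin{equation}\label{eq:cvec}
c_k'=-c_k,\qquad c_j'=c_j+[\epsilon b_{kj}]_+\,c_k\quad(j\neq k).
\end{equation}
The sequence is a \emph{$\sigma$-period} if it returns to the initial seed relabeled by the permutation $\sigma$. By synchronicity \cite{Nak}, this property does not depend on the coefficients, and it holds if and only if the final $c$-vectors are $c_j=e_{\sigma(j)}$.

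Let $\G^{(0)}=(\g_1,\dots,\g_n)$ be a configuration for which the sequence is admissible. Let $\epsilon_r$ be the sign used at step $r$ in \eqref{eq:cvec}, and set
$$\G^{(r)}=\mu^{\epsilon_r}_{k_r}\G^{(r-1)},\qquad \Theta=h_m\circ\dots\circ h_1:\cC\longrightarrow\cC,$$
where $h_r$ is the one-sided twist with sign $\epsilon_r$ along the $k_r$-th curve of $\G^{(r-1)}$.

\begin{thm}\label{thm:period}
If the sequence is a $\sigma$-period, then the following equalities hold in $\cC$:
\begin{enumerate}
\item $\g_j^{(m)}=\g_{\sigma(j)}$ for all $j$;
\item $\Theta(\g_i)=\g_i$ for all $i$.
\end{enumerate}
\end{thm}

These are different statements. A curve of the configuration is reversed when we mutate at it, whereas $h_r$ fixes its class. Part (1) concerns the attaching circles and part (2) the belt circles.

\subsection{The Fukaya category of the surface}\label{ssec:fuk}
Let $\cF$ be the $2$-periodic topological Fukaya category of $\Sigma$ over $\C$. It is the category of global sections of the Kashiwara--Schapira stack on a ribbon graph onto which $\Sigma$ retracts, and it does not depend on the graph \cite{DK}. A class $\delta\in\cC$ with a rank one local system defines an object, by gluing local objects along its reduced edge path, cf.~\cite[Section 4]{HKK}. We call it an \emph{object on $\delta$}. These objects are preserved by changes of the graph, and reversing the orientation is the shift.

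\begin{lemma}\label{lem:fuk}
Let $\g$ be an embedded curve with $[\g]\neq0$ in homology, and $S$ an object on $\g$. Let $X$ be an object on a class $\delta\in\cC$, not isomorphic to $S$ or $S[1]$.
\begin{enumerate}
\item $\End(S)\cong H^*(S^1)$. We denote its odd generator by $\pt$.
\item The odd and even parts of $\Hom(S,X)$ have bases indexed by the positive and negative crossings of $\delta$ with $\g$, in minimal position. The composition $\Hom(X,S)\otimes\Hom(S,X)\to\End(S)$ is a perfect pairing with values in $\C\,\pt$. Composition with $\pt$ is zero on both spaces.
\item The universal extensions
$$X\to X^+\to S\otimes\Hom^\odd(S,X),\qquad S\otimes\Hom^\odd(X,S)^*\to X^-\to X$$
are objects on $h^+_\g\delta$ and $h^-_\g\delta$. They commute with rescaling the holonomy of $X$.
\item If an object on a class in $\cC$ is isomorphic to $S$, then that class is $\g$.
\end{enumerate}
\end{lemma}

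\begin{proof}
Each component of $\Sigma\setminus\g$ meets $\partial\Sigma$, so we can choose a trivalent ribbon graph that contains $\g$ as a cycle. A neighborhood of this cycle is a circle with legs on its two sides. Sections over it are $2$-periodic constructible sheaves on the circle with singular support in the legs, as in the local model of \cite[Section 4.2]{CL24}.

The object $S$ is a rank one local system on the circle and vanishes on the legs. Morphisms to and from $S$, and their cones, are thus computed in this neighborhood. This gives (1). It also gives (2) and (3) when $\delta$ is $\g$ or $\bar\g$, since all morphisms then vanish.

Otherwise, the restriction of $X$ is a direct sum with one summand for each passage of $\delta$ through the neighborhood. Let $\pi:\R\to S^1$ be the universal cover. Each summand is $\pi_!\C_I$ or its shift, according to the direction of the passage. Here $I$ is a bounded interval, whose ends are open or closed according to the sides of the two legs. Thus $I$ is half-open exactly when the passage does not cross $\g$.

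We have $\Hom(S,\pi_!\C_I)=H^*_c(I)$, and $\Hom(\pi_!\C_I,S)$ is its dual under composition into $H^1(S^1)$. This space is zero if $I$ is half-open. Otherwise it is a line, whose parity is determined by the sign of the crossing. We fix the orientation convention for $\cF$ so that positive crossings are odd. The compositions in (2) are computed one summand at a time, and the vanishing statements hold by parity.

The extensions in (3) are also computed one summand at a time. There are exact sequences
\begin{gather*}
0\to\pi_!\C_{(a,b)}\to\pi_!\C_{(a,b+2\pi)}\to S\to0,\qquad
0\to S\to\pi_!\C_{[a,b+2\pi]}\to\pi_!\C_{[a,b]}\to0,\\
0\to\pi_!\C_{(b,a+2\pi)}\to S\to\pi_!\C_{[a,b]}\to0\qquad(0<b-a<2\pi).
\end{gather*}
They show that each extension inserts one turn along $\g$ into the affected passage. The restrictions to the legs do not change, and the holonomy can be rescaled on a leg. This proves (3).

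For (4), the rank of an object on an edge counts the passages of its reduced path through that edge, and the parity records their direction.
\end{proof}

\subsection{A graded model}\label{ssec:graded}
Choose an object $S_j$ on each $\g_j$. Fix $i$ and choose a second object $K$ on $\g_i$, with a different holonomy. Let $\cA$ be a minimal, strictly unital, $\Z/2$-graded $A_\infty$-model for the full subcategory of $\cF$ on these $n+1$ objects. Define a $\Z$-graded $A_\infty$-category $\cA_\hbar$ with the same objects by
$$\hom^d_{\cA_\hbar}(X,Y)=\begin{cases}\hom_\cA^{d\bmod2}(X,Y)&\text{if }d\geq2,\text{ or }d=1\text{ and }X\neq Y,\\ \C\cdot1_X&\text{if }d=0\text{ and }X=Y,\\ 0&\text{otherwise,}\end{cases}$$
and with the operations of $\cA$. These operations are well defined. Indeed, an $A_\infty$-product of morphisms of positive degree has degree at least $2$, where nothing has been discarded, and the morphisms of degree $0$ are multiples of strict units.

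Set $R=\C[\hbar]$ with $|\hbar|=2$. The inclusions $\hom^d\to\hom^{d+2}$ make $\cA_\hbar$ linear over $R$, and setting $\hbar=1$ recovers $\cA$. Let $\cT$ be the triangulated category of twisted complexes over $\cA_\hbar$, and let $\Pi:\cT\to\cF$ be the exact functor given by $\hbar=1$. From now on $\hom$ denotes morphism complexes in $\cT$, and $\Hom^d$ their cohomology.

A complex of $R$-modules has \emph{type} $E\subset\Z$ if its cohomology is a finitely generated free $R$-module whose generators have degrees in $E$. Such a complex is quasi-isomorphic to its cohomology. If $\hom(X,Y)$ has type $\{1,2\}$, then $\Pi$ identifies $\Hom^1(X,Y)$ and $\Hom^2(X,Y)$ with the odd and even morphisms from $\Pi X$ to $\Pi Y$.

\begin{lemma}\label{lem:ext}
Let $M'\to M\to M''$ be an exact triangle in which $M'$ and $M''$ have type $\{1,2\}$. If $M'$ has type $\{2\}$ or $M''$ has type $\{1\}$, then $M$ has type $\{1,2\}$.
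\end{lemma}

\begin{proof}
The connecting map has degree one. It sends generators of degree $1$ to $\C$-linear combinations of generators of degree $2$. It sends generators of degree $2$ into $H^3(M')=\hbar H^1(M')$, and this component vanishes by hypothesis. Its kernel and cokernel are therefore free, with generators in degrees $1$ and $2$.
\end{proof}

\subsection{Mutations in the graded model}\label{ssec:clean}
A collection $(S_1,\dots,S_n;K)$ in $\cT$ is \emph{clean} if $\hom(X,Y)$ has type $\{1,2\}$ for any two distinct members $X,Y$, and the cohomology of each $\hom(S_j,S_j)$ is free on the identity and one class of degree $3$. The initial collection is clean by construction.

Let $S=S_k$. The mutation $\mu^+_k$ replaces $S$ by $S[-1]$, and each other member $X$ by the universal extension
\begin{equation}\label{eq:mut}
X\longrightarrow X'\longrightarrow S\otimes V_X,\qquad V_X:=\Hom^1(S,X).
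\end{equation}
Dually, $\mu_k^-$ replaces $S$ by $S[1]$ and uses the triangles $S\otimes\Hom^1(X,S)^*\to X'\to X$.

\begin{prop}\label{prop:clean}
Let $(S_1,\dots,S_n;K)$ be clean. Suppose that the $\Pi S_j$ are objects on the curves of a configuration $\G$ for which $k$ is admissible. Suppose also that $\Pi K$ is an object on a class $\delta\in\cC$, and is not isomorphic to $\Pi S_k$ or its shift.

Then the collection obtained by $\mu^\pm_k$ is clean, and $\Pi$ sends it to objects on $\mu^\pm_k\G$ and $h^\pm_{\g_k}\delta$.
\end{prop}

\begin{proof}
We treat $\mu^+_k$. The other case is the same argument in the opposite category. Since $\Pi$ identifies $V_X$ with the space of odd morphisms, the last assertion is Lemma \ref{lem:fuk}(3). Also, $\Pi$ is injective in each degree on free modules, so we can compute compositions by Lemma \ref{lem:fuk}(2). Let $X$ and $Y$ be members other than $S$.

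\emph{Morphisms from $S$.} In the triangle
$$\hom(S,X)\to\hom(S,X')\to\hom(S,S)\otimes V_X,$$
the connecting map sends $1\otimes v$ to $v$ and $\pt\otimes v$ to zero. Thus $\hom(S,X')$ has type $\{2,3\}$, and $\hom(S[-1],X')$ has type $\{1,2\}$.

\emph{Morphisms to $S$.} In the triangle
$$V_X^*\otimes\hom(S,S)\to\hom(X',S)\to\hom(X,S),$$
the connecting map vanishes on $\Hom^1(X,S)$ and maps $\Hom^2(X,S)$ isomorphically onto $V_X^*\otimes\pt$. Thus the cohomology of $\hom(X',S)$ is free, generated by $V_X^*$ in degree $0$ and by $\Hom^1(X,S)$ in degree $1$. Hence $\hom(X',S[-1])$ has type $\{1,2\}$.

\emph{The remaining morphisms.} Consider the free module $F=V_X^*\otimes V_Y\otimes R$, generated in degree $1$. Composition of $X'\to S\otimes V_X$ with elements of $V_Y$ gives a map $F\to\hom(X',Y)$. Let $Q$ be its cone. This map factors through the first term of each of the triangles
\begin{gather*}
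V_X^*\otimes\hom(S,Y)\to\hom(X',Y)\to\hom(X,Y),\\
\hom(X',S)\otimes V_Y[-1]\to\hom(X',Y)\to\hom(X',Y').
\end{gather*}
In both first terms, $F$ is the summand spanned by the generators of degree $1$. The octahedral axiom gives exact triangles
\begin{gather}
V_X^*\otimes\Hom^2(S,Y)\otimes R\longrightarrow Q\longrightarrow\hom(X,Y),\label{eq:tri1}\\
Q\longrightarrow\hom(X',Y')\longrightarrow\Hom^1(X,S)\otimes V_Y\otimes R.\label{eq:tri2}
\end{gather}
The first term of \eqref{eq:tri1} has type $\{2\}$ and the last term of \eqref{eq:tri2} has type $\{1\}$. If $X\neq Y$, two applications of Lemma \ref{lem:ext} show that $\hom(X',Y')$ has type $\{1,2\}$.

Finally, let $X=Y=S_j$. If $V_X=0$, then $X'=X$. Otherwise, admissibility says that $\g_j$ has no negative crossings with $\g_k$, so $\Hom^2(S,X)=0$ and $\Hom^1(X,S)=0$. Then \eqref{eq:tri1} and \eqref{eq:tri2} give $\hom(X',X')\simeq\hom(X,X)$. The generator in degree $0$ can be taken to be the identity, since $X'\neq0$.
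\end{proof}

\subsection{Proof of Theorem \ref{thm:period}}\label{ssec:periodproof}
Apply the mutations $\mu^{\epsilon_r}_{k_r}$ to the initial collection, and denote the results by $(S_1^{(r)},\dots,S_n^{(r)};K^{(r)})$. By Lemma \ref{lem:fuk}(3), the condition on $\Pi K$ in Proposition \ref{prop:clean} excludes at most one value of the initial holonomy of $K$ at each step. We choose the holonomy outside this finite set. Then all the collections are clean, $\Pi S_j^{(r)}$ is an object on $\g_j^{(r)}$, and $\Pi K^{(m)}$ is an object on $\Theta(\g_i)$.

Let $\cS\subset\cT$ be the triangulated subcategory generated by the $S_j$. For each $r$, the objects $S_j^{(r)}$ generate $\cS$, have no morphisms of negative degree, and have only scalar multiples of identities in degree $0$. Their extension closure $\cH_r$ is therefore the heart of a bounded $t$-structure on $\cS$, of finite length and with these simple objects \cite[1.3.13--14]{BBD}. Set $\cH=\cH_0$. By \eqref{eq:mut} and admissibility, the classes of the $S_j^{(r)}$ in $K_0(\cS)=\Z^n$ obey \eqref{eq:cvec}. They are thus the $c$-vectors.

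We claim that each $S_j^{(r)}$ lies in $\cH$ or in $\cH[-1]$. Assume this for $r-1$. The object $S_{k_r}^{(r-1)}$ lies in $\cH$ if $\epsilon_r=+$, and in $\cH[-1]$ if $\epsilon_r=-$. In both cases, the shift that replaces it lies in $\cH$ or $\cH[-1]$, and the other new simple objects are extensions of old ones. Hence the objects of $\cH_r$ have $\cH$-cohomology only in degrees $0$ and $1$. It follows that $\cH_r$ is a tilt of $\cH$, with torsion pair $(\cH_r\cap\cH,\ \cH_r\cap\cH[-1])$, cf.~\cite{HRS}. A simple object is torsion or torsion-free, which proves the claim.

Now suppose that the sequence is a $\sigma$-period. The class of $S_j^{(m)}$ is $e_{\sigma(j)}$. By the claim, it is an object of $\cH$ of length one, and so $S_j^{(m)}\cong S_{\sigma(j)}$. Applying $\Pi$ and Lemma \ref{lem:fuk}(4) proves (1).

For (2), note that $K^{(m)}\cong K$ in the Verdier quotient $\cT/\cS$, by \eqref{eq:mut}. Both objects belong to clean collections whose first $n$ members are the $S_j$, up to order. Hence both are objects $X$ that satisfy
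\begin{equation}\label{eq:domain}
\Hom^0(X,\cS^{\geq0})=0,\qquad\Hom^0(\cS^{\leq0},X)=0,
\end{equation}
for the $t$-structure with heart $\cH$. We show that $\cT\to\cT/\cS$ is fully faithful on such objects $X,Y$, following the argument for the fundamental domain of a cluster category \cite{Ami}.

A morphism $X\to Y$ that vanishes in the quotient factors through some $Z\in\cS$. By \eqref{eq:domain} it factors through $\tau^{\leq-1}Z$, and then it is zero.

A morphism in the quotient is represented by a roof $X\xrightarrow{f}Y'\leftarrow Y$, with an exact triangle $Y\to Y'\to Z\to Y[1]$ and $Z\in\cS$. The composite $X\to Z$ factors through $\tau^{\leq-1}Z$. The composite $\tau^{\leq-1}Z\to Y[1]$ vanishes by \eqref{eq:domain}, so $\tau^{\leq-1}Z\to Z$ lifts to $Y'$. Subtract the resulting map $X\to\tau^{\leq-1}Z\to Y'$ from $f$. This does not change the morphism in the quotient, and the difference lifts to $Y$.

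Thus $K^{(m)}\cong K$ in $\cT$. Applying $\Pi$ and Lemma \ref{lem:fuk}(4) gives $\Theta(\g_i)=\g_i$.\hfill$\Box$

\section{Proofs of the main results}\label{sec:proofs}

We now combine Sections \ref{sec:pres} and \ref{sec:period}. Subsection \ref{ssec:mainproof} proves Theorem \ref{thm:main} and Subsection \ref{ssec:cors} deduces its corollaries.

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:mainproof}
We first prove the corresponding statement in $W$.

\begin{thm}\label{thm:W}
Let $P'=(\G',\iota')$ and $P''=(\G'',\iota'')$ be obtained from $P_0$ by admissible sequences of surgeries with the same seed. Then a compactly supported symplectomorphism of $W$ takes $L(P')$ to $L(P'')$. Moreover, a diffeomorphism of $\Sigma$ takes the classes of $\G'$ to those of $\G''$, compatibly with the relabeling that identifies the two seeds.
\end{thm}

\begin{proof}
Reverse the first sequence and follow it by the second. This gives a chain of moves and inverse moves from $P'$ to $P''$. Its sequence of indices is admissible for $\G'$ and is a $\sigma$-period for some $\sigma$. By Proposition \ref{prop:transport}, the chain defines a bijection $\Theta'$ of $\cC$ such that
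$$\cB(P'',\Theta'\ba)=\cB(P',\ba)\quad\text{for all }\ba.$$

By \eqref{eq:twists}, $\Theta'$ is a composite of diffeomorphisms and of one-sided twists along the curves being mutated. By \eqref{eq:twists} again, changing the sign of a one-sided twist only inserts a diffeomorphism, and all diffeomorphisms can be moved to the end. Hence there is a diffeomorphism $f$ with $\Theta'=f\circ\Theta$ and $\G''=f\G^{(m)}$ as lists of classes, where $\Theta$ and $\G^{(m)}$ are as in Theorem \ref{thm:period} for $\G^{(0)}=\G'$. That theorem gives
$$\g''_j=f\g'_{\sigma(j)}=\Theta'(\g'_{\sigma(j)}).$$

This proves the last assertion. It also shows that $\cB(P'',\G'')=\cB(P',\G')$, up to reordering. By \eqref{eq:belt}, the two belt links are Legendrian isotopic, and Proposition \ref{prop:belt} applies.
\end{proof}

Let $\Phi$ be the symplectomorphism from Theorem \ref{thm:W}. Conjugate it by the backward Liouville flow, for a time large enough that its support and both Lagrangians lie in the neighborhood $U$ of Subsection \ref{ssec:surgery}. Extending by the identity gives a compactly supported symplectomorphism of $\R^4$ that takes $L'$ to $L''$. The group of such symplectomorphisms is contractible \cite{Gro} and $H^1_c(\R^4)=0$, so this map is the time-one map of a compactly supported Hamiltonian isotopy. This proves Theorem \ref{thm:main}.\hfill$\Box$

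\subsection{Proofs of the corollaries}\label{ssec:cors}

\begin{proof}[Proof of Corollary \ref{cor:braids}]
If the initial filling has $b_1\leq1$, the link is the unknot or the Hopf link and the result follows from \cite{EP,Tho}. Assume otherwise.

The initial system of \cite{CG24} is taut, since any two of its curves intersect with constant sign. After each surgery, the curves in \cite{CG24} are tightened by triple point moves and by removing bigons, which are moves (M1). By \cite[Theorem 1.1]{CG24}, every sequence of surgeries is admissible and the resulting filling induces the mutated seed. Thus every seed occurs. Hamiltonian isotopic fillings have the same toric chart, and hence the same seed, as recalled in \cite[Section 1]{CG24}. Theorem \ref{thm:main} gives the converse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:charts}]
Theorem \ref{thm:main} is (4)$\Rightarrow$(1). The implication (1)$\Rightarrow$(2) is the Hamiltonian invariance of the charts, see \cite[Section 3.4]{CL24} and \cite[Appendix B]{CL22}, and (2)$\Rightarrow$(3) is trivial.

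For (3)$\Rightarrow$(4), the rank one charts are tori with character lattice $H_1(\Sigma,\mathfrak t)$. A surgery changes the merodromies by a cluster $\mathcal X$-transformation \cite{STW}, see also \cite[Section 4]{CW}. By the separation formula \cite[Proposition 3.13]{FZ}, the merodromy of $L''$ along a class $\alpha$ has the form
$$(\text{Laurent monomial})\cdot\prod_jF_j^{\pm\langle\g''_j,\alpha\rangle}$$
in the coordinates of $L'$. Here the $F_j$ are the $F$-polynomials of the second seed with respect to the first, evaluated at the monodromies along the $\g'_i$.

Since $\D$ gives a skeleton, the $\g''_j$ are a basis of $H_1(\Sigma)$. Since $\mathfrak t$ meets every boundary component, there is a class $\alpha$ dual to any given $\g_j''$. If the two charts coincide, its merodromy is a unit on $T_1(L')$, and so $F_j$ is a monomial. By \cite{DWZ}, $F_j$ has constant term $1$, and it equals $1$ only for an initial cluster variable. The two clusters are therefore equal, and so are the seeds \cite{Nak}.
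\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loops}]
The cluster modular group $\cG$ consists of the permutations of the labeled seeds that preserve exchange matrices and commute with mutations and relabelings. By Theorem \ref{thm:W}, each labeled seed $s$ determines an ordered configuration up to homotopy and diffeomorphism, which we denote by $[\G_s]$. The type $[\G_{\mu_ks}]$ depends only on $[\G_s]$ and $k$. Hence, for $g,g'\in\cG$, if $[\G_{gs}]=[\G_{g's}]$ for one $s$, the same holds for all $s$.

It follows that $\cG_0=\{g:[\G_{gs_0}]=[\G_{s_0}]\}$ is a subgroup, where $s_0$ is the initial seed, and that its cosets are distinguished by $[\G_{gs_0}]$. Since all indices are admissible, the curves of $\G_{gs_0}$ have geometric intersection numbers $|b_{jk}|$. Only finitely many types of configurations have these numbers, so $\cG_0$ has finite index.

Let $g\in\cG_0$. After moves (M1) and (M2), a presentation with labeled seed $gs_0$ has the form $(\G_0,\Phi)$, for a Liouville automorphism $\Phi$ of $W=\R^4$. The map $\Phi$ sends any sequence of surgeries that starts at $P_0$ to one with the same indices that starts at $(\G_0,\Phi)$. By Theorem \ref{thm:main}, $\Phi(L_s)$ is Hamiltonian isotopic to $L_{gs}$ for all $s$.

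The contactomorphism $\partial\Phi$ of $S^3$ fixes $\La$ and is contact isotopic to the identity \cite{Eli}. Such an isotopy moves $\La$ along a Legendrian loop. Lift it to the symplectization and cut it off. The time-one map acts on fillings by concatenation with the trace of the loop. It agrees with $\Phi$ at infinity, and so it differs from $\Phi$ by a compactly supported Hamiltonian diffeomorphism \cite{Gro}.
\end{proof}

\subsection{A comment on generality}
The ambient space $\R^4$ enters the proof of Theorem \ref{thm:main} only through Gromov's theorem, in its last step. Theorem \ref{thm:W} thus applies to a filling with a taut $\bL$-compressing system in any Liouville $4$-manifold, for instance the cotangent bundle of a punctured surface. It shows that two mutated fillings with the same seed differ by a compactly supported symplectomorphism. We do not know whether this symplectomorphism is Hamiltonian in general.

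\begin{thebibliography}{STWZ19}

\bibitem[Ami09]{Ami} C.~Amiot, \emph{Cluster categories for algebras of global dimension 2 and quivers with potential}, Ann. Inst. Fourier 59 (2009).

\bibitem[Ang88]{Ang88} S.~Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).

\bibitem[Ang05]{Ang05} S.~Angenent, \emph{Curve shortening and the topology of closed geodesics on surfaces}, Ann. of Math. 162 (2005).

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BRW25]{BRW} J.~Breen, A.~Roy and L.~Wang, \emph{Regular Lagrangians in Lefschetz fibrations}, arXiv:2510.12170.

\bibitem[Cas22]{Cas} R.~Casals, \emph{Lagrangian skeleta and plane curve singularities}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem[CG22]{CG22} R.~Casals and H.~Gao, \emph{Infinitely many Lagrangian fillings}, Ann. of Math. 195 (2022).

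\bibitem[CG24]{CG24} R.~Casals and H.~Gao, \emph{A Lagrangian filling for every cluster seed}, Invent. Math. 237 (2024).

\bibitem[CL22]{CL22} R.~Casals and W.~Li, \emph{Conjugate fillings and Legendrian weaves}, arXiv:2210.02039.

\bibitem[CL24]{CL24} R.~Casals and W.~Li, \emph{Positive microlocal holonomies are globally regular}, arXiv:2409.07435.

\bibitem[CW24]{CW} R.~Casals and D.~Weng, \emph{Microlocal theory of Legendrian links and cluster algebras}, Geom. Topol. 28 (2024).

\bibitem[CZ22]{CZ} R.~Casals and E.~Zaslow, \emph{Legendrian weaves: $N$-graph calculus, flag moduli and applications}, Geom. Topol. 26 (2022).

\bibitem[DWZ10]{DWZ} H.~Derksen, J.~Weyman and A.~Zelevinsky, \emph{Quivers with potentials and their representations II}, J. Amer. Math. Soc. 23 (2010).

\bibitem[DK18]{DK} T.~Dyckerhoff and M.~Kapranov, \emph{Triangulated surfaces in triangulated categories}, J. Eur. Math. Soc. 20 (2018).

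\bibitem[Eli92]{Eli} Y.~Eliashberg, \emph{Contact 3-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier 42 (1992).

\bibitem[EP96]{EP} Y.~Eliashberg and L.~Polterovich, \emph{Local Lagrangian 2-knots are trivial}, Ann. of Math. 144 (1996).

\bibitem[FZ07]{FZ} S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras IV: coefficients}, Compos. Math. 143 (2007).

\bibitem[GSW24]{GSW} H.~Gao, L.~Shen and D.~Weng, \emph{Augmentations, fillings, and clusters}, Geom. Funct. Anal. 34 (2024).

\bibitem[Gir01]{Gir} E.~Giroux, \emph{Sur les transformations de contact au-dessus des surfaces}, Monogr. Enseign. Math. 38 (2001).

\bibitem[GM17]{GM} E.~Giroux and P.~Massot, \emph{On the contact mapping class group of Legendrian circle bundles}, Compos. Math. 153 (2017).

\bibitem[Gra89]{Gra} M.~Grayson, \emph{Shortening embedded curves}, Ann. of Math. 129 (1989).

\bibitem[Gro85]{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

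\bibitem[HKK17]{HKK} F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem[HRS96]{HRS} D.~Happel, I.~Reiten and S.~Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. 120 (1996).

\bibitem[Hug24]{Hug} J.~Hughes, \emph{Legendrian loops and cluster modular groups}, arXiv:2403.12951.

\bibitem[Lut77]{Lut} R.~Lutz, \emph{Structures de contact sur les fibr\'es principaux en cercles de dimension trois}, Ann. Inst. Fourier 27 (1977).

\bibitem[Nag13]{Nag} K.~Nagao, \emph{Donaldson--Thomas theory and cluster algebras}, Duke Math. J. 162 (2013).

\bibitem[Nak21]{Nak} T.~Nakanishi, \emph{Synchronicity phenomenon in cluster patterns}, J. London Math. Soc. 103 (2021).

\bibitem[Sei10]{Sei} P.~Seidel, \emph{Suspending Lefschetz fibrations, with an application to local mirror symmetry}, Comm. Math. Phys. 297 (2010).

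\bibitem[STW16]{STW} V.~Shende, D.~Treumann and H.~Williams, \emph{On the combinatorics of exact Lagrangian surfaces}, arXiv:1603.07449.

\bibitem[STWZ19]{STWZ} V.~Shende, D.~Treumann, H.~Williams and E.~Zaslow, \emph{Cluster varieties from Legendrian knots}, Duke Math. J. 168 (2019).

\bibitem[Smi21]{Smi} I.~Smith, \emph{Floer theory of higher rank quiver 3-folds}, Comm. Math. Phys. 388 (2021).

\bibitem[Tho25]{Tho} B.~Thomson, \emph{The Legendrian Hopf link has exactly two Lagrangian fillings}, arXiv:2506.15111.

\bibitem[Yau17]{Yau} M.-L.~Yau, \emph{Surgery and isotopy of Lagrangian surfaces}, Proceedings of the Sixth International Congress of Chinese Mathematicians, Vol.~II (2017).

\end{thebibliography}

\end{document}
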